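\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\sgn{\operatorname{sgn}}
\def\dist{\operatorname{dist}}
\def\eps{\epsilon}
\def\cR{\mathcal R}
\def\cA{\mathcal A}
\def\cB{\mathcal B}

\title[Right-angled corners of vortex patches]{Instantaneous Loss of Right-Angled Corners in Vortex Patches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine what the planar Euler flow does to a non-degenerate right-angled corner of a vortex patch. Right angles are equilibria of the leading-order dynamics, and in numerical experiments they appear to survive. We prove that at every small positive time the corner has become either a cusp or a point with a tangent line. The sign of an explicit integral over the initial patch selects the outcome. We also find the sharp shape of the new boundary and the very small scale at which the change takes place. The result covers all rectangles: a square immediately becomes a $C^1$-domain, and every other rectangle acquires exactly two cusps.
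\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
A vortex patch is a solution $\omega=\chi_{\Omega(t)}$ of the Euler equation
\begin{equation}\label{euler}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp\Psi,\qquad \Delta\Psi=\omega\quad\text{in }\mathbb R^2 .
\end{equation}
By theorems of J.-Y. Chemin \cite{Ch} and A. Bertozzi--P. Constantin \cite{BC}, a boundary of class $C^{1,\gamma}$ keeps this regularity for all time. The proofs rest on a bound for $D^2\Psi$. At a corner this bound fails, because $\Psi$ contains a term of order $r^2|\log r|$. The solution is still unique \cite{Y}, and its boundary stays smooth away from the trajectory of the corner \cite{Da}. The question is what happens to the corner itself.

The computations of A. Cohen--R. Danchin \cite{CD} and J.A. Carrillo--J. Soler \cite{CS} indicate that acute angles close and obtuse angles open. Right angles are reported in \cite{CS} to be approximately preserved for short times. T. Elgindi--I.-J. Jeong \cite{EJ} proved that a single acute or obtuse corner cannot evolve continuously in time, and they derived a model in the variable $t|\log r|$. They also showed that right angles are generically ill-posed in the same sense, but left their actual evolution open. T. Elgindi--M.J. Jo \cite{EJo} justified the model for acute corners. They proved that the density of the patch in the disc of radius $r$ about the corner tends to zero along times $t(r)\to0$. On the other hand, D. Huang--J. Tong--X. Zheng \cite{HTZ} have constructed uniformly rotating patches with $90^\circ$ corners, so some right angles do persist.

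In this paper we describe the evolution of right angles at fixed positive times. There are three obstacles.

(i) A right angle is an equilibrium of the model in \cite{EJ,EJo}. Its fate is decided by terms which the model discards, and these depend on the whole patch.

(ii) The equilibrium is unstable, with growth rate $|\log r|/\pi$ at distance $r$. At any $t>0$ infinitely many scales have left it, and they do not do so at a fixed value of $t|\log r|$.

(iii) The known regularity estimates degenerate at the corner.

We follow the approach of J. Andersson--H. Shahgholian--G.S. Weiss \cite{ASW} to cross singularities of $\Delta u=-\chi_{\{u>0\}}$. They project the solution, at each scale, onto the homogeneous harmonic polynomials of degree two. The remainder is bounded and is close to the explicit Newtonian potential of a cross. That potential determines how the projection grows and turns from one scale to the next. We do the same for $\Psi$, and couple the resulting equations in the scale variable to the motion of the two edges. In fluid mechanics, the splitting of $u$ into a linear strain and an $O(r)$ remainder is known from \cite{KS,EJ}. At a right angle the remainder is at least as large as the effect we are looking for, so we have to identify it, as in \cite{ASW}.

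Let $\Omega_0$ be bounded by a Jordan curve made of finitely many $C^{1,\gamma_0}$-arcs, $\gamma_0>0$, which meet at angles in $(0,2\pi)$. Suppose that $0$ is a corner with tangent cone $\{0<\arg x<\beta_0\}$, where $\beta_0\in\{\pi/2,3\pi/2\}$. Let $u_0$ be the initial velocity and $n$ the outer normal. Put
\[
h(x)=-\frac1{2\pi}\,\frac{x_1^2-x_2^2}{|x|^4},\qquad \varpi=\frac12-\frac{\beta_0}{4\pi},\qquad
\xi_1=\lim_{r\to0}\int_{\Omega_0\setminus B_r}h\,dx .
\]
If $\xi_1=0$, then the integral
\[
\xi_2=\int_{\partial\Omega_0}h(x)\,\big(u_0(x)-u_0(0)-\varpi x^\perp\big)\cdot n\,d\mathcal H^1
\]
converges (Section \ref{secgrowth}). We say that the corner has \emph{order} $\nu=1$ if $\xi_1\neq0$, and order $\nu=2$ if $\xi_1=0\ne\xi_2$. In both cases we write $\xi=\xi_\nu$. Let $\Phi_t$ be the flow, and let $\beta(t,r)$ be the angular measure of $\Omega(t)\cap\partial B_r(\Phi_t(0))$.

\begin{theoremA}
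Suppose that the corner has order $\nu\in\{1,2\}$, and let $\beta_\infty=\beta_0-\frac\pi2\sgn\xi$. There are $t_0,r_0>0$ such that the following holds for $0<t\le t_0$.

(i) The set $\partial\Omega(t)\cap B_{r_0}(\Phi_t(0))$ consists of two arcs which are $C^1$ up to $\Phi_t(0)$ and meet there at the interior angle $\beta_\infty$. In particular, a convex right angle becomes a cusp if $\xi>0$ and becomes flat if $\xi<0$.

(ii) For fixed $t$, as $r\to0$,
\[
|\beta(t,r)-\beta_\infty|=\exp\Big(-\big(\tfrac\nu2+o(1)\big)\big(\log\log\tfrac1r\big)^2\Big).
\]

(iii) The transition takes place at the radius $r_*=t^{\nu\pi/t}$. That is, for each $\kappa\in(0,1)$, as $t\to0$,
\[
\sup_{r_*^{1-\kappa}\le r\le t}|\beta(t,r)-\beta_0|\to0,\qquad
\sup_{0<r\le r_*^{1+\kappa}}|\beta(t,r)-\beta_\infty|\to0 .
\]

(iv) The velocity $u(t)$ is Lipschitz in $B_{r_0}(\Phi_t(0))$. Its Lipschitz constant there is $(\frac\nu2+o(1))\,t^{-1}\log\frac1t$ as $t\to0$.
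\end{theoremA}

\begin{theoremB}
Let $\Omega_0=(0,a)\times(0,b)$ with $a\ge b$, and let $t>0$ be small.

(i) If $a>b$, all corners have order $1$. Those at $(a,0)$ and $(0,b)$ have become cusps, and $\partial\Omega(t)$ is $C^1$ everywhere else.

(ii) If $a=b$, all corners have order $2$, and $\partial\Omega(t)$ is a $C^1$ Jordan curve.
\end{theoremB}

\begin{remark}
1) If $\xi_1=0$, an arbitrarily small bump on one edge makes $\xi_1\ne0$. So Theorem A describes the generic right angle. We make no claim when $\xi_1=\xi_2=0$.

2) Part (iii) accounts for the observation in \cite{CS}. Formally, $r_*<10^{-31}$ at $t=0.1$.
\end{remark}

Both theorems are proved in Section \ref{secconc}. The main step is Proposition \ref{boot}.

\section{Notation}
We identify $\mathbb R^2$ with $\mathbb C$, assume $\gamma_0\le1/4$, and put $\gamma=\gamma_0/2$. From now on we move with the particle starting at $0$, so that
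\[
\omega(t,z)=\chi_{\Omega(t)}(z+\Phi_t(0)),\qquad v(t,z)=u(t,z+\Phi_t(0))-u(t,\Phi_t(0)).
\]
We write $z=e^{-\ell+i\theta}$, regard $\zeta=\ell+i\theta$ as a point of the cylinder $\mathbb C/2\pi i\mathbb Z$, and set
\[
Q=v/\bar z,\qquad G=v/z=Qe^{-2i\theta}.
\]
Particles then move according to $\dot\ell=-\Re G$, $\dot\theta=\Im G$.

\begin{definition}
We call $\omega$ a \emph{wedge} over an interval $J$ if there are $C^{1,\gamma}$-functions $\theta_1<\theta_2<\theta_1+2\pi$ on $J$ such that the part of the patch with $\ell\in J$ is $\{\theta_1(\ell)<\theta<\theta_2(\ell)\}$. The graphs of $\theta_1,\theta_2$ are the \emph{edges}. We put
\[
p_j=\partial_\ell\theta_j,\qquad \beta=\theta_2-\theta_1,\qquad q=\beta_0-\beta,
\]
and denote by $Q_j(\ell),G_j(\ell)$ the values of $Q,G$ on the $j$-th edge. The deviation from an exact sector is measured by
\begin{gather*}
P(\ell)=\max_j\Big(|p_j(\ell)|+\sup_{m\in J,\ 0<|m-\ell|\le1}\frac{|p_j(\ell)-p_j(m)|}{|\ell-m|^\gamma}\Big),\\
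N(\ell)=e^{-\dist(\ell,\partial J)/2}+\sup_{m\in J}e^{-|\ell-m|/2}P(m),\\
E=Nd^{-1/2},\qquad\text{where } d(\ell)=\min\{1,\dist(\ell,\partial J)\}.
\end{gather*}
\end{definition}
The function $\log N$ is $\frac12$-Lipschitz. By scaling, the initial patch is a wedge over a half-line, with
\begin{equation}\label{init}
|\theta_1|+|\theta_2-\beta_0|+P\le Ce^{-\gamma_0\ell}\qquad\text{at }t=0 .
\end{equation}

\section{Preliminaries}
We use three classical results.

\begin{theorem}[{\cite{Y}, \cite[Chapter 8]{MB}}]\label{yud}
For a bounded measurable set $\Omega_0$, equation \eqref{euler} has a unique global solution with bounded vorticity. Its flow consists of area-preserving homeomorphisms, and $\Omega(t)=\Phi_t(\Omega_0)$. If initial patches converge in measure inside a fixed ball, then the flows converge locally uniformly and the vorticities converge in $C([0,1];L^1)$.
\end{theorem}

\begin{theorem}[{\cite{Ch,BC}, \cite[Chapter 8]{MB}}]\label{smooth}
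If $\partial\Omega_0$ is a $C^{1,\gamma_0}$ Jordan curve, then $\Phi_t|_{\partial\Omega_0}$ is a $C^{1,\gamma_0}$-embedding for all $t$, with bounds that are locally uniform in $t$.
\end{theorem}
By interpolation, this embedding is continuous in $t$ with values in $C^{1,\gamma}$.

\begin{theorem}[{Plemelj--Privalov, \cite[Chapter 2]{Mu}}]\label{priv}
Let $\Gamma\subset\mathbb C$ be the graph of a function whose derivative has $C^\gamma(\mathbb R)$-norm at most $3$. Let $f\in C^\gamma(\Gamma)$ have support of diameter at most $3$. Then $\int_\Gamma f(\zeta')(\zeta-\zeta')^{-1}d\zeta'$ has $C^\gamma$-norm at most $C(\gamma)\|f\|_{C^\gamma}$ on each of the two components of $\mathbb C\setminus\Gamma$.
\end{theorem}

\section{The velocity of a wedge and its projection}
Let $k(\zeta)=(1-e^{-\zeta})^{-1}$. In our coordinates the Biot--Savart law reads
\begin{equation}\label{BS}
Q(\zeta)=-\frac i{2\pi}\iint\omega(m,\phi)\,e^{2i\phi}\,k(\zeta-m-i\phi)\,dm\,d\phi .
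\end{equation}
The mean of $k(\ell+i\theta)$ in $\theta$ is $\chi_{\{\ell>0\}}$. We define
\begin{equation}\label{Sdef}
S(\ell)=\frac1{2\pi}\int_0^{2\pi}Q(\ell+i\theta)\,d\theta=-\frac i{2\pi}\iint_{m<\ell}\omega\,e^{2i\phi}\,dm\,d\phi .
\end{equation}
By Green's formula, $S(\ell)$ is the mean of $\partial_{\bar z}v$ over $B_r$, $r=e^{-\ell}$. Hence $S\bar z=\nabla^\perp\Pi$, where $\Pi$ is the homogeneous harmonic quadratic whose Hessian is closest to $D^2\Psi$ in $L^2(B_r)$. This is the projection of \cite{ASW}.

\begin{lemma}\label{basic}
Let $|\omega|\le1$ be supported in a fixed ball. Then
\[
|Q-S|\le C,\qquad|\partial_\ell S|\le1,\qquad|S|\le\max\{\ell,0\}+C,
\]
and $|Q(\zeta)-Q(\zeta')|\le C|\zeta-\zeta'|^{1/2}$ for $|\zeta-\zeta'|\le1$. Moreover
\begin{equation}\label{CR}
\partial_\theta Q=i\partial_\ell Q-\omega e^{2i\theta}.
\end{equation}
\end{lemma}
\begin{proof}
The poles of $k$ are the points of $2\pi i\mathbb Z$, and they are simple with residue $1$. The function $k-\chi_{\{\ell>0\}}$ and the derivatives of $k$ decay like $e^{-|\ell|}$. The estimates follow from \eqref{BS} and \eqref{Sdef}. The identity follows from $\partial_{\bar\zeta}k=\pi\delta_0$.
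\end{proof}

The next lemma identifies the remainder $Q-S$. Put
\[
c(\beta)=\frac1{2\pi}\int_0^\beta(\pi-\phi)e^{2i\phi}\,d\phi,\qquad\text{so that}\quad\Im c(\beta_0)=\varpi .
\]

\begin{lemma}\label{static}
Let $\omega$ be a wedge over a compact interval $J$ with $P\le1$. In the interior of $J$ we have $S'=(e^{2i\theta_1}-e^{2i\theta_2})/4\pi$, and:

(i) $\partial_\ell Q=S'+O(E)$ off the edges.

(ii) $G_1=Se^{-2i\theta_1}+c(\beta)+O(E)$ and $G_2=Se^{-2i\theta_2}-\overline{c(\beta)}+O(E)$.

(iii) $Q_j'=S'+O(E)$, and for $|\ell-m|\le2$,
\[
|Q_j'(\ell)-Q_j'(m)|\le C\big(E(\ell)+E(m)\big)|\ell-m|^\gamma .
\]
\end{lemma}
\begin{proof}
Put $g_j=e^{2i\theta_j}/4\pi$ and $\zeta_j(m)=m+i\theta_j(m)$. Then $S'=g_1-g_2$ by \eqref{Sdef}. Fix an interior point $\ell'$, and let $d,N$ be the values at $\ell'$. We work in the strip $|\ell-\ell'|\le d/4$, $\theta_1\le\theta\le\theta_1+2\pi$.

Split \eqref{BS} into the parts $m\in J$ and $m\notin J$. In the first part move $\partial_\ell$ onto the density. Its derivative is a measure carried by the two edges and by the two arcs over $\partial J$. Off the edges this gives
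\[
\partial_\ell Q(\zeta)=S'(\ell')+\sum_{j=1}^2(-1)^{j+1}\int_Jg_j'(m)\big[k(\zeta-\zeta_j(m))-\chi_{\{m<\ell'\}}\big]dm+R(\zeta).
\]
Here $R$ is a sum of three integrals with bounded densities: one over $\{m\notin J\}$ with kernel $k'$, one over the left arc with kernel $k-1$, and one over the right arc with kernel $k$. Thus $R$ is holomorphic in the strip, and
\begin{equation}\label{Rb}
|R|\le CN\log(e/d),\qquad|R'|\le CN/d .
\end{equation}

Let $\vartheta$ be a cutoff with $\vartheta=1$ for $|m-\ell'|\le d/2$, $\vartheta=0$ for $|m-\ell'|\ge d$, and $|\vartheta'|\le C/d$. Remove from the $j$-th integral the three terms
\[
\int\frac{\vartheta(m)g_j'(m)}{\zeta-\zeta_j(m)-2\pi i\lambda}\,dm,\qquad\lambda=-1,0,1 .
\]
Since $|g_j'(m)|\le Ne^{|m-\ell'|/2}$, what is left satisfies \eqref{Rb}. Each removed term is a Cauchy integral over a translate of an edge, with density $\vartheta g_j'/(1+ip_j)$ of $C^\gamma$-norm at most $CNd^{-\gamma}$. Each of the regions $\{\theta_1<\theta<\theta_2\}$ and $\{\theta_2<\theta<\theta_1+2\pi\}$ lies on one side of every such translate. So Theorem \ref{priv} applies, however close the edges are to each other. In the part of the strip belonging to either region we obtain
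\begin{equation}\label{loc}
\|\partial_\ell Q-S'(\ell')\|_{C^\gamma}\le CNd^{-\gamma}\log(e/d).
\end{equation}
This proves (i).

Outside the patch $Q$ is holomorphic, so $Q_j'$ is $(1+ip_j)$ times the exterior trace of $\partial_\ell Q$. Hence \eqref{loc} gives (iii) for $|\ell-m|\le\frac14\max\{d(\ell),d(m)\}$. For the other pairs use the supremum bound at both points, together with $|S''|\le CN$ and $d^{-2\gamma}\log(e/d)\le Cd^{-1/2}$.

Finally, integration by parts gives
\[
Q_j-S=\frac1{2\pi}\int_{\theta_j}^{\theta_j+2\pi}(\theta-\theta_j-\pi)\,\partial_\theta Q\,d\theta .
\]
Insert \eqref{CR} and (i). The constant $iS'$ contributes zero, and the term $-\omega e^{2i\theta}$ yields (ii).
\end{proof}

We write the projection in the frame of the first edge:
\[
Z=U+iW=Se^{-2i\theta_1},\qquad U_1=U,\qquad U_2=\Re(Se^{-2i\theta_2})=-U\cos2q+W\sin2q .
\]
A \emph{characteristic} is the $\ell$-coordinate of a particle on an edge. We denote differentiation along the characteristics of the $j$-th edge by $D_j$.

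\begin{lemma}\label{evol}
Let a patch as in Theorem \ref{smooth} be a wedge over $J(t)$ with $P\le1$. At interior points,
\begin{gather}
\partial_\ell q=p_1-p_2,\qquad
\partial_\ell U=\frac{\cos^2q}{2\pi}+2p_1W,\qquad
\partial_\ell W=-\frac{\sin2q}{4\pi}-2p_1U,\label{ell}\\
\partial_tq=U\sin2q+2W\cos^2q+O(E+N|S|),\label{qt}\\
D_jp_j=-2U_jp_j-\frac{\sin2q}{4\pi}+O(E+N^2|S|),\label{pt}\\
|\partial_\ell G_j|\le C(1+E+N|S|).\label{Gl}
\end{gather}
Formula \eqref{qt} also holds for $D_jq$. If $\ell(t),m(t)$ are characteristics of the $j$-th edge with $|\ell-m|\le2$, then $\Delta p=p_j(t,\ell)-p_j(t,m)$ satisfies
\begin{equation}\label{pair}
\frac d{dt}\Delta p=-2U_j(t,\ell)\Delta p+O\big(E(\ell)+E(m)+N(\ell)^2|S(\ell)|\big)|\ell-m|^\gamma .
\end{equation}
\end{lemma}
\begin{proof}
The formula for $S'$ gives \eqref{ell}. The edges are transported, so $\partial_t\theta_j=\Im G_j+p_j\Re G_j$. The explicit terms $c$ and $-\bar c$ in Lemma \ref{static} (ii) have the same imaginary part, and \eqref{qt} follows. The difference between $D_jq$ and $\partial_tq$ is $O(N(1+|S|))$.

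Next, $\partial_\ell G_j=-2ip_jG_j+Q_j'e^{-2i\theta_j}$, which gives \eqref{Gl}. Differentiating the particle equations along the edge, we get
\[
D_jp_j=\Im\big((1+ip_j)\partial_\ell G_j\big)=-2p_j\Re G_j+2p_j^2\Im G_j+\Im\big((1+ip_j)Q_j'e^{-2i\theta_j}\big).
\]
Here $\Re G_j=U_j+O(1)$, $N\le2$, and $\Im(S'e^{-2i\theta_j})=-\sin(2q)/4\pi$. This proves \eqref{pt}. For \eqref{pair}, subtract the last identity at the two points. The differences of $p_j$ and $\theta_j$ are $O(N|\ell-m|^\gamma)$. Those of $G_j$ and $Q_j'$ are bounded by \eqref{Gl} and Lemma \ref{static} (iii).
\end{proof}

\section{Growth of the angle defect}\label{secgrowth}
By \eqref{Sdef}, $\Im S(\ell)=\int_{|x|>e^{-\ell}}\omega h\,dx$. The integral of $h$ over any circular arc $\{|x|=r,\ 0<\arg x<\beta_0\}$ is zero. So \eqref{init} shows that $\xi_1$ exists and that $\Im S(0,\ell)=\xi_1+O(e^{-\gamma_0\ell})$. Lemma \ref{static} (ii) then gives
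\begin{equation}\label{G0}
\Im G_j(0,\ell)=\varpi-(-1)^j\xi_1+O(\ell e^{-\gamma_0\ell}).
\end{equation}
On the $j$-th edge,
\[
(v-\varpi x^\perp)\cdot n\,d\mathcal H^1=\pm|x|^2(\Im G_j+p_j\Re G_j-\varpi)\,d\ell .
\]
Hence, if $\xi_1=0$, the integral $\xi_2$ converges absolutely, and its part inside $B_{e^{-\ell}}$ is $O(e^{-\gamma\ell})$.

We first compute the strain which the large scales impose on the small ones. No regularity at positive times is used here.

\begin{lemma}\label{early}
Let the corner have order $\nu$ and let $t$ be small. If a particle of the first edge is at $\ell+i\theta$ at time $t$, with $C\le\ell\le2t^{-1/8}$, then
\[
\Im\big(S(t,\ell)e^{-2i\theta}\big)=\xi t^{\nu-1}+O\big(t^{\nu-3/4}+e^{-\gamma\ell}\big).
\]
\end{lemma}
\begin{proof}
By Lemma \ref{basic}, a particle at level $m\le1/t$ moves at most $Ct(1+|m|)$ on the cylinder up to time $t$. The initial boundary has bounded length in each band of unit width. Therefore, for $s\le t$ and all $m$,
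\begin{equation}\label{area}
\int_m^{m+1}\!\!\int_0^{2\pi}|\omega(s)-\omega(0)|\le Ct(1+|m|).
\end{equation}
The integral of $1/|\zeta|$ over a set of area $A$ is at most $C\sqrt A$. So, at levels up to $\ell+2$,
\begin{equation}\label{dQ}
|S(s)-S(0)|\le Ct\ell^2,\qquad|Q(s)-Q(0)|\le Ct^{1/2}\ell .
\end{equation}
If $\nu=1$, the claim follows from \eqref{dQ}, $|S|\le C\ell$ and $|\theta|\le C(t\ell+e^{-\gamma_0\ell})$.

Let $\nu=2$. By \eqref{G0}, \eqref{dQ} and Lemma \ref{basic}, particles on either edge near level $\ell$ have $\dot\theta=\varpi+O(t^{1/2}\ell+\ell e^{-\gamma_0\ell})$. Pass to the frame rotating with angular velocity $\varpi$. In it $\tilde\omega(s,x)=\omega(s,e^{i\varpi s}x)$ is transported by
\[
\tilde v(s,x)=e^{-i\varpi s}v(s,e^{i\varpi s}x)-\varpi x^\perp .
\]
For $s\le t$ and levels in $[\ell,\ell+1]$, the boundary stays within the angle $\alpha=C(t^{3/2}\ell+\ell e^{-\gamma_0\ell})$ of the rays $\arg x=0,\beta_0$.

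Let $\varphi$ be $h$ times a radial cutoff which is $1$ at levels below $\ell$ and $0$ at levels above $\ell+1$. An exact sector contributes nothing between these levels, so
\[
\Im\big(S(t,\ell)e^{-2i\theta}\big)=\int\tilde\omega(t)\varphi\,dx+O(\ell\alpha).
\]
At time $0$ this integral is $O(e^{-\gamma\ell})$, because $\xi_1=0$. Its time derivative is $\int\tilde\omega\,\tilde v\cdot\nabla\varphi\,dx$. At time $0$ the derivative equals $\xi_2+O(e^{-\gamma\ell})$, by the divergence theorem. Since $|\nabla\varphi|\le C|x|^{-3}$, the bounds \eqref{area}, \eqref{dQ} and Lemma \ref{basic} show that the contribution of each unit band to the derivative changes by $O(t\ell^2+t^{1/2}\ell)$ up to time $t$. There are $O(\ell)$ bands. The total error is thus $O(t^{3/2}\ell^2+e^{-\gamma\ell})$, and $t^{3/2}\ell^2\le4t^{5/4}$.
\end{proof}

Linearizing Lemma \ref{evol} at $q=p_j=W=0$, $U=\ell/2\pi$, leads to
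\begin{equation}\label{lin}
\partial_tq=\frac\ell\pi q+2W,\qquad
\partial_tp_j=(-1)^j\frac\ell\pi p_j-\frac q{2\pi},\qquad
\partial_\ell W=-\frac\ell\pi p_1-\frac q{2\pi}.
\end{equation}
Let $I_0,I_1$ be the modified Bessel functions.

\begin{lemma}\label{bessel}
The functions
\begin{align*}
q^0&=2\xi\int_0^tI_0(\ell s/\pi)(t-s)^{\nu-1}ds,\\
p_j^0&=-\frac\xi\pi\int_0^ts\,\big(I_0+(-1)^jI_1\big)(\ell s/\pi)(t-s)^{\nu-1}ds,\\
W^0&=\xi t^{\nu-1}-\frac{\xi\ell}\pi\int_0^t(I_0-I_1)(\ell s/\pi)(t-s)^{\nu-1}ds
\end{align*}
solve \eqref{lin}, and $t^\nu\le q^0/\xi\le2I_0(t\ell/\pi)t^\nu$. There is $T\ge10^5$ such that, for $t\ell=T$,
\[
\frac15<-\frac{\ell p_1^0}{q^0}<\frac3{10},\qquad-\frac{p_2^0}{tq^0}>\frac3{10},\qquad-\frac12<\frac{tW^0}{q^0}<-\frac18 .
\]
\end{lemma}
\begin{proof}
The equations follow from $I_0'=I_1$ and $(x(I_0\pm I_1))'=I_0\pm x(I_0\pm I_1)$. The bounds for $q^0$ hold because $I_0$ is increasing and $I_0(0)=1$. The three quotients depend only on $t\ell$. As $x\to\infty$ we have $I_0(x)\sim e^x/\sqrt{2\pi x}$ and $1-I_1(x)/I_0(x)\sim1/(2x)$. So, as $t\ell\to\infty$, the integrals concentrate at $s/t=1$, and the quotients tend to $1/4$, $1/\pi$ and $-1/4$.
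\end{proof}

\section{Controlling the movement of the edges}
Fix $T$ as in Lemma \ref{bessel}, $\eta=1/100$ and $K=1+4|\xi|I_0(T/\pi)$. We choose $\ell_0$ large, $t_0$ small, $L$ large and $\rho$ small, in this order. Constants $C$ may depend on $\Omega_0$ and $T$, but not on these four parameters. In this section $o(1)$ denotes a quantity which these choices make as small as we please.

Round off the corners of $\Omega_0$ inside discs of radius $\rho$, so that Theorem \ref{smooth} applies. \emph{Throughout this section we work with the rounded patch.} It satisfies \eqref{init} for $\ell\le L$. Put
\begin{gather*}
\eps(\ell)=\exp\big(\ell_0^{1/10}-\ell^{1/10}\big),\qquad
\ell_*(t)=\frac{\nu\pi}t\log\frac1t,\qquad
\sigma(t,\ell)=\frac{\min\{\ell,\ell_*(t)\}}{2\pi},\\
\ell_-(t)=\ell_0(1+3t),\qquad\ell_+(t)=L-L^{1/2}\log(1+Lt),\qquad\ell_c=\ell_+-L^{1/8},
\end{gather*}
and $J(t)=[\ell_-(t),\ell_+(t)]$. The right end of $J(t)$ recedes with speed
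\[
V(t)=\frac{L^{3/2}}{1+Lt}\ge\frac12L^{1/2}.
\]
We have $\ell_-\le\ell_0+1$ and $\ell_c\ge L/2$. Moreover
\begin{equation}\label{eps}
e^{-\gamma\ell}=o(\eps)\ \text{ for }\ell\ge\ell_0,\qquad\eps\le t^{10}\ \text{ for }\ell\ge t^{-1/8}.
\end{equation}
By Theorem \ref{yud}, Lemma \ref{early} holds for the rounded patch when $\ell_0\le\ell\le\min\{L,t^{-1/8}\}$, with $\eps$ in place of $e^{-\gamma\ell}$.

We divide the points $(t,\ell)$ with $\ell\in J(t)$ into three regions:
\[
\cR_1=\{\ell\le\ell_c,\ t\ell\le T\},\qquad\cR_2=\{\ell\le\ell_c,\ t\ell\ge T\},\qquad\cR_3=\{\ell\ge\ell_c\}.
\]
The evolution is linear in $\cR_1$ and nonlinear in $\cR_2$. The layer $\cR_3$ shields both from the scales beyond $\ell_+$, about which we assume nothing. The slopes will be measured against the angle itself, by the weight
\[
w=t^{3/4}|\sin2q|+\eps\ \text{ in }\cR_1\cup\cR_2,\qquad w=w(t,\ell_c)\,e^{(\ell-\ell_c)/4}\ \text{ in }\cR_3 .
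\]
In $\cR_2$ we use the variables
\[
\psi=\log|\tan q|,\qquad\mu=W\cot q,\qquad y_j=-\frac{2p_j}{\sin2q}.
\]
A right angle corresponds to $\psi=-\infty$, and a cusp or a flat point to $\psi=+\infty$.

In Lemmas \ref{kin}--\ref{slopes} we assume that the following hypotheses hold on an interval $[0,t^*]\subset[0,t_0]$. All regions are restricted to these times.
\begin{itemize}
\item[(H1)] $\omega(t)$ is a wedge over $J(t)$, and $P\le\min\{1,w\}$.
\item[(H2)] In $\cR_1$, $|q|\le Kt^\nu+\eps$.
\item[(H3)] At points of $\cR_2$ with $t\ell>T$ we have $t\sgn\xi\,\sin2q\ge\eps$ and $|Z-\sigma|\le\eta\sigma$. If in addition $\psi<-1$, then $-\eta\sigma\le\mu\le0$.
\end{itemize}

\begin{lemma}\label{kin}
(i) $N\le3\min\{1,w\}$.

(ii) In $\cR_1\cup\cR_2$ we have $|S|\le C\min\{\ell,t^{-1}\log\frac1t\}$. Within distance $2L^{1/8}$ of $\ell_+$ we have $|S|+|G|\le CL^{-3/8}V$.

(iii) A particle lying over $J(t)$ at time $t$ lay over $J(s)$ at each time $s\le t$, with $d\ge\min\{1,t-s\}$. It visits the regions in increasing order of their indices.

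(iv) The integral of $|S|+s^{-3/4}+d^{-1/2}$ over the times $s$ which a characteristic spends within distance $2$ of $\cR_3$ is $o(1)$.

(v) The distance between two characteristics of the same edge changes by at most a factor $2$.
\end{lemma}
\begin{proof}
By (H1), $|\partial_\ell\sin2q|\le4w$. So $\log w$ is $\frac12$-Lipschitz in $\ell$. Also $w(t,\ell_-)\ge1/2$ and $w(t,\ell_+)\ge\eps(L)\exp(L^{1/8}/4)\ge1$. This gives (i).

The first bound in (ii) follows from Lemma \ref{basic} and (H3). The second follows from the first and $|\partial_\ell S|\le1$.

Near $\ell_-$, particles have speed at most $2\ell_0$, while $\dot\ell_-=3\ell_0$. Near $\ell_c$ and $\ell_+$ they have speed at most $V/2$. Since $|\dot\ell|\le2\ell$, the product $t\ell$ increases along trajectories. This gives (iii).

Over the times in (iv) we have $\int V\,ds\le CL^{1/8}$. These times therefore form an interval of length at most $CL^{-3/8}$, and $\int|S|\,ds\le CL^{-1/4}$. Together with (iii) this gives (iv).

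In $\cR_1\cup\cR_2$ we have $N|S|\le C(t^{-1/3}+\ell\eps)$, and $\ell\eps$ is bounded in terms of $\ell_0$. By \eqref{Gl}, (iii) and (iv), the integral of $|\partial_\ell G_j|$ along any characteristic is $o(1)$. This gives (v).
\end{proof}

To estimate $P(t,\ell)$, let $\ell(s)$ be the characteristic of the $j$-th edge through $(t,\ell)$. Let $m(s)$ be a second one, with $m=m(t)\in J(t)$ and $0<|m-\ell|\le1$. By a \emph{slope quantity} we mean either of
\[
x(s)=p_j(s,\ell(s)),\qquad x(s)=\frac{p_j(s,\ell(s))-p_j(s,m(s))}{|\ell-m|^\gamma}.
\]
Let $E^*$ be the sum of $E$ at the two points. By \eqref{pt}, \eqref{pair} and Lemma \ref{kin} (v),
\begin{equation}\label{xeq}
|x|\le CN,\qquad\dot x=-2U_jx+O\big(|\sin2q|+E^*+N^2|S|\big).
\end{equation}

\begin{lemma}\label{R1}
In $\cR_1$ we have $q=q^0+O(t^{\nu+1/4})+o(\eps)$. In particular (H2) holds strictly, and $w$ is comparable to $t^{\nu+3/4}+\eps$. As long as $(s,\ell(s))\in\cR_1$, slope quantities satisfy $|x(s)|\le Cs^{\nu+1}+o(\eps)$. On the curve $t\ell=T$ we have $\xi q>0$ and
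\begin{equation}\label{start}
\begin{gathered}
\psi=-\nu\log\ell+O(1),\qquad0<\sigma y_1<\frac1{6\pi},\qquad y_2>\frac t4,\\
-\frac1t<\mu<0,\qquad\Big|U-\frac\ell{2\pi}\Big|\le\frac1t .
\end{gathered}
\end{equation}
\end{lemma}
\begin{proof}
Fix $(t,\ell)\in\cR_1$. We consider the earlier points with the same $\ell$ and those on the two backward characteristics. They lie in $\cR_1$, at levels $\ell+O(1)$. At these points
\[
|q|\le C(t^\nu+\eps),\qquad N\le C(t^{\nu+3/4}+\eps),\qquad|S|\le C\ell\le C/t ,
\]
and $\int_0^td^{-1/2}ds\le2t^{1/2}$. Integrating \eqref{ell} from $\ell_-$ gives
\[
|U-\ell/2\pi|\le C(\ell_0)+Ct^{\nu+3/4}\ell^2\le Ct^{-1/4}.
\]
Since $U_2=-U+O(\ell|q|)$, also $U_2=-\ell/2\pi+O(t^{-1/4})$. By \eqref{eps}, the initial values of $q$ and $x$ are $o(\eps)$, and $t\ell\eps=O(t^{10})+o(\eps)$.

Gronwall's inequality in \eqref{xeq}, with $t\ell\le T$, now gives the bound for slope quantities. Next integrate \eqref{qt} at fixed $\ell$, and \eqref{pt} along the characteristic. In the latter use $q(s,\ell(s))=q(s,\ell)+O(t^{\nu+3/4}+\eps)$. For $t'\le t$ we obtain
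\begin{equation}\label{duh}
\begin{aligned}
q(t',\ell)&=2\int_0^{t'}e^{(t'-s)\ell/\pi}W(s,\ell)\,ds+O(t^{\nu+1/2})+o(\eps),\\
p_j(t,\ell)&=-\frac1{2\pi}\int_0^te^{(-1)^j(t-s)\ell/\pi}q(s,\ell)\,ds+O(t^{\nu+5/4})+o(\eps).
\end{aligned}
\end{equation}
The functions of Lemma \ref{bessel} satisfy these identities without errors.

For $\ell\le t^{-1/8}$, Lemma \ref{early} and $W^0=\xi t^{\nu-1}+O(t^\nu\ell)$ give
\begin{equation}\label{Wout}
|W-W^0|\le C(t^{\nu-3/4}+\eps).
\end{equation}
For $\tau\le T$, let $M(\tau)$ be the supremum of $t^{3/4-\nu}|W-W^0|$ over the points of $\cR_1$ with $t^{-1/8}\le\ell\le\tau/t$, or $0$ if there are none. It is finite, because $t\ge L^{-8}$ at such points. From \eqref{duh} and \eqref{Wout},
\begin{equation}\label{diff}
\begin{aligned}
|q-q^0|&\le Ct^{\nu+1/4}(1+M(t\ell))+o(\eps),\\
|p_j-p_j^0|&\le Ct^{\nu+5/4}(1+M(t\ell))+o(\eps).
\end{aligned}
\end{equation}
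For $\ell\ge t^{-1/8}$, \eqref{ell} gives $\partial_\ell W=-\ell p_1/\pi-q/2\pi+O(t^{\nu+1/2})$. Hence
\[
|\partial_\ell(W-W^0)|\le Ct^{\nu+1/4}(1+M(t\ell)).
\]
Integrating from $t^{-1/8}$, we find $M(\tau)\le C+C\int_0^\tau M$. Thus $M(T)\le C$. The remaining assertions follow from this bound, \eqref{diff} and Lemma \ref{bessel}.
\end{proof}

We split $\cR_2$ into $\cA=\{\psi\le-1\}$ and $\cB=\{\psi\ge-1\}$, and put
\[
\delta(t)=\frac{\log\log(1/t)}{\log(1/t)} .
\]
The next lemma is the heart of the proof. The sign of $\mu$ forces $\psi$ to increase with $\ell$ in $\cA$. The turning of the projection can then be summed over the scales like a geometric series.

\begin{lemma}\label{R2}
In $\cR_2$,
\begin{equation}\label{Zest}
t\sgn\xi\,\sin2q\ge2\eps,\qquad|Z-\sigma|\le4/t+C\delta\sigma\le\eta\sigma/2 .
\end{equation}
In $\cA$ we have $t\ell\le C\log\ell$ and
\begin{equation}\label{Aest}
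-\frac{\eta\sigma}2\le-\frac3t\le\mu<0,\qquad\psi=\nu\log\frac1t\,\Big(\frac\ell{\ell_*}-1+O(\delta)\Big).
\end{equation}
In $\cB$ we have $\ell\ge(1-C\delta)\ell_*$. There is a constant $C_1$ such that, for $\ell\ge\bar\ell:=(1+C_1\delta)\ell_*$,
\begin{gather}
\psi+1\ge\frac25\log\frac1t\,\log\frac\ell{\bar\ell},\label{Blow}\\
\psi=\frac\nu2\Big(\log^2\ell-\log^2\frac1t\Big)+O(\log\ell\,\log\log\ell).\label{Basym}
\end{gather}
\end{lemma}
\begin{proof}
\emph{Step 1: the equations.} In $\cR_2$ we have $E=N\le Ct^{3/4}|\sin2q|$ and $|y_j|\le4t^{3/4}$. So Lemmas \ref{evol} and \ref{kin} give
\begin{gather}
\partial_t\psi=2(U+\mu)+O(t^{-1/3}),\qquad\partial_\ell\psi=y_2-y_1,\label{psi}\\
D_jy_j=\frac1{2\pi}-a_jy_j+O(t^{1/3}),\label{y}\\
\partial_\ell W=\Big(y_1U-\frac1{4\pi}\Big)\sin2q,\qquad\partial_\ell U=\frac{\cos^2q}{2\pi}-y_1W\sin2q .\label{UW}
\end{gather}
Here $a_j=2U_j+2(U+\mu)\cos2q$, that is,
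\[
a_1=4U\cos^2q+2\mu\cos2q,\qquad a_2=2\mu .
\]
The formula for $\partial_t\psi$ holds for $D_j\psi$ too. By (H3), $|\mu|=|W|e^{-\psi}\le\eta\sigma e^{-\psi}$, and $|\mu|\le3\eta\sigma$ throughout $\cR_2$. Since $\sigma\ge T/(2\pi t)$,
\begin{equation}\label{mono}
1.9\,\sigma\le\partial_t\psi,\ D_j\psi\le2.1\,\sigma .
\end{equation}
Thus every characteristic, and every line $\ell=\text{const}$, enters $\cR_2$ in $\cA$ and crosses into $\cB$ at most once. Along either kind of curve,
\begin{equation}\label{muint}
\int_{\cB}|\mu|\,dt\le\int_{-1}^\infty e^{-\psi}d\psi=e .
\end{equation}

Since $\int_0^{t_0}\sigma\,dt\le C\log^2\ell$, \eqref{start} and \eqref{mono} give $|\psi|\le C\log^2\ell$. As $|\sin2q|=1/\cosh\psi$ and $\ell\ge T/t$, the first inequality in \eqref{Zest} follows.

For $\ell^{-1}\log\ell\le t\le\ell^{-1/2}$ we have $\sigma\ge(\log\ell)/(2\pi t)$. By \eqref{start} and \eqref{mono}, $\psi$ therefore exceeds $-1$ after the time $C\ell^{-1}\log\ell$. Hence
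\begin{equation}\label{crude}
t\ell\le C\log\ell,\qquad\log\ell=\log\tfrac1t+O(\log\log\tfrac1t)\qquad\text{in }\cA .
\end{equation}

\emph{Step 2: monotonicity in $\cA$.} In $\cA$ we have $\cos^2q\ge0.88$, so $a_1\ge3.4\,\sigma$. Also $|D_1\log\sigma|=o(\sigma)$: this derivative is bounded where $\ell<\ell_*$, and at most $2/t$ where $\ell>\ell_*$. By \eqref{y}, $\sigma y_1$ increases when it equals $0$ and decreases when it equals $1/6\pi$. Since $\mu\le0$, we also have $D_2y_2\ge1/7$ as long as $y_2\ge0$. Starting from \eqref{start} we conclude that
\begin{equation}\label{cone}
0\le\sigma y_1\le\frac1{6\pi},\qquad y_2\ge\frac t7,\qquad\partial_\ell\psi\ge\frac t7-\frac t{3T}\ge\frac t8\qquad\text{in }\cA .
\end{equation}
Consequently each nonempty time slice of $\cA$ is an interval with left end $T/t$, and on it
\[
\int_{T/t}^\ell e^{\lambda\psi}\,dm\le\frac8{\lambda t}e^{\lambda\psi(\ell)},\qquad\lambda=1,2 .
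\]

\emph{Step 3: the projection in $\cA$.} By \eqref{cone} and (H3), $0\le y_1U<1/4\pi$. So $\sgn\xi\cdot W$ decreases in $\ell$, at a rate of at most $e^\psi/2\pi$. With \eqref{start} we get $0<-\sgn\xi\cdot W\le3e^\psi/t$. This is the first part of \eqref{Aest}, as $T\ge10^5$.

Similarly $|\partial_\ell U-1/2\pi|\le e^{2\psi}$, and therefore
\begin{equation}\label{ZA}
|Z-\ell/2\pi|\le4/t\qquad\text{in }\cA .
\end{equation}
Now \eqref{psi} reads $\partial_t\psi=\ell/\pi+O(1/t)$. Integrating from the time $T/\ell$ gives
\[
\psi=t\ell/\pi-\nu\log\ell+O(\log(t\ell)).
\]
By \eqref{crude}, this is the second part of \eqref{Aest}. It shows that $\ell<(1+C_1\delta)\ell_*$ in $\cA$ for a suitable $C_1$, and that $\ell=(1+O(\delta))\ell_*$ where $\psi=-1$. Hence $\ell\ge(1-C\delta)\ell_*$ in $\cB$, and \eqref{ZA} gives \eqref{Zest} in $\cA$.

\emph{Step 4: the projection in $\cB$.} Let $\ell\ge\bar\ell(t)$, and define $t'\le t$ by $(1+C_1\delta(t))\ell_*(t')=\ell$. Since $\delta(t')\le\delta(t)$, the point $(t',\ell)$ lies in $\cB$. Also $\ell/\bar\ell=\ell_*(t')/\ell_*(t)\le(t/t')^2$. By \eqref{mono},
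\[
\psi(t,\ell)+1\ge0.95\,\nu\int_{t'}^t\frac{\log(1/s)}s\,ds\ge\frac25\log\frac1t\,\log\frac\ell{\bar\ell}.
\]
This is \eqref{Blow}. It implies that the integral of $e^{-\psi/2}$ over a time slice of $\cB$ is at most $C\delta\ell_*$.

Consider a characteristic of the first edge which enters $\cB$ at time $t_1$. By \eqref{y}, $y_1$ stays nonnegative. Since $a_1\ge-2|\mu|$, \eqref{muint} gives $y_1(t)\le C(y_1(t_1)+t-t_1)$. Along the characteristic, $\sigma(t)\le C\sigma(s)$ for $s\le t$. So \eqref{cone} and \eqref{mono} yield
\[
\sigma y_1\le C\Big(1+\int_{t_1}^t\sigma\,ds\Big)\le C(2+\psi).
\]
By \eqref{UW}, $|\partial_\ell Z|\le C(2+\psi)e^{-\psi}\le Ce^{-\psi/2}$ in $\cB$. Integrating from the point where $\psi=-1$ and using \eqref{ZA}, we find
\begin{equation}\label{ZB}
Z=\big(1+O(\delta)\big)\frac{\ell_*}{2\pi}=\frac\nu{2t}\Big(\log\frac1t+O\big(\log\log\tfrac1t\big)\Big)\qquad\text{in }\cB .
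\end{equation}
This completes the proof of \eqref{Zest}.

Finally, a line $\ell=\text{const}$ enters $\cB$ at a time $t_2$ with $\log(1/t_2)=\log\ell+O(\log\log\ell)$. Integrating \eqref{psi} from $t_2$ to $t$, with \eqref{ZB} and \eqref{muint}, gives \eqref{Basym}.
\end{proof}

\begin{lemma}\label{slopes}
In all three regions, $P=o(1)\min\{1,w\}$.
\end{lemma}
\begin{proof}
We follow a slope quantity $x$ through the regions. In $\cR_1$, Lemma \ref{R1} gives $|x|=o(w)$.

In $\cR_2$, \eqref{xeq} and \eqref{qt} show that $X=x/\sin2q$ satisfies
\[
\dot X=-a_jX+O(1),\qquad a_j\ge-2|\mu| .
\]
At the time $t_1$ of entry, $|X|\le Ct_1$ by Lemma \ref{R1}. If the characteristic is in $\cA$ at times $s<s'$, then $s'/s\le C\log(1/s)$ by \eqref{crude}. So \eqref{Aest} and \eqref{muint} give
\[
\exp\int_s^t2|\mu|\le C\log^6(1/s).
\]
Hence $|X(t)|\le Ct\log^6(1/t)$, and again $|x|=o(w)$. Note that $w\le2$ in $\cR_1\cup\cR_2$.

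We claim that $w(s)\le Cw(t)$ for $s\le t$ along a characteristic in $\cR_3$. The factor $e^{(\ell-\ell_c)/4}$ grows at a logarithmic rate of at least $V/8$. The product $t\ell_c(t)$ is increasing. While it is at most $T$, the factor $w(t,\ell_c)$ is comparable to the increasing function $t^{\nu+3/4}+\eps(\ell_c(t))$. Afterwards it is comparable to $t^{3/4}/\cosh\psi(t,\ell_c(t))$, and
\[
\Big|\frac d{dt}\psi(t,\ell_c(t))\Big|\le3\sigma+8t^{3/4}V\le V/8 .
\]
This proves the claim.

Integrating $|\partial_\ell\sin2q|\le4w$ from $\ell_c$ gives $|\sin2q|\le Ct^{-3/4}\min\{1,w\}$ in $\cR_3$. So \eqref{xeq} yields
\[
|\dot x|\le C\big(|S|+s^{-3/4}+d(\ell(s))^{-1/2}+d(m(s))^{-1/2}\big)\min\{1,w\}.
\]
When the characteristic enters $\cR_3$, or at time $0$ if it starts there, we have $|x|=o(1)\min\{1,w\}$. The claim and Lemma \ref{kin} (iv) finish the proof.
\end{proof}

\begin{proposition}\label{boot}
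Hypotheses (H1)--(H3), and hence Lemmas \ref{kin}--\ref{slopes}, hold on $[0,t_0]$.
\end{proposition}
\begin{proof}
The hypotheses hold at $t=0$ by \eqref{init} and \eqref{eps}. Let $t^*\le t_0$ be the supremum of the times up to which they hold. The boundary depends continuously on $t$ in $C^{1,\gamma}$, so they hold at $t^*$.

By Lemmas \ref{R1} and \ref{R2}, the inequalities in (H2) and (H3) are strict at time $t^*$. This includes the points with $t^*\ell=T$ or $\psi=-1$. By Lemma \ref{slopes}, the inequality in (H1) holds with a small factor.

The ends of $J(t)$ move inwards strictly faster than the particles near them. So for $t$ slightly larger than $t^*$, the boundary over $J(t)$ comes from the two edges over $J(t^*)$, and it again consists of two graphs over all of $J(t)$. By continuity and compactness the hypotheses persist for a short time. Hence $t^*=t_0$.
\end{proof}

\section{Conclusion}\label{secconc}
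\begin{proof}[Proof of Theorem A]
Let first $\rho\to0$ and then $L\to\infty$. The numbers $\ell_0,t_0$ and all constants stay fixed, and $\ell_c\ge L/2$. By Theorem \ref{yud}, the flows and the projections $S$ converge. By (H1) and the Arzel\`a--Ascoli theorem, the edges converge locally in $C^1$. Their limits are disjoint because $\Phi_t$ is a homeomorphism.

So for $0<t\le t_0$ the original patch is a wedge over $[\ell_0+1,\infty)$, with
\[
P\le\min\{1,\ t^{3/4}|\sin2q|+\eps\}.
\]
It satisfies (H2) for $t\ell\le T$ and \eqref{Zest} for $t\ell\ge T$. The formula for $\psi$ in \eqref{Aest} holds for $T/t\le\ell\le(1-C\delta)\ell_*$, and \eqref{Blow}, \eqref{Basym} hold for $\ell\ge\bar\ell$. Put $r_0=e^{-\ell_0-2}$.

For $t\ell\ge T$, continuity and \eqref{Zest} give $0<\sgn\xi\cdot q<\pi/2$. Therefore
\[
|\beta-\beta_\infty|=\frac\pi2-|q|=\arctan e^{-\psi},
\]
and \eqref{Basym} proves (ii).

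It follows that $p_j(t,\cdot)$ is integrable and tends to $0$ as $\ell\to\infty$. So $\theta_j$ has a limit, and so does the unit tangent $e^{i(\theta_j-\arctan p_j)}$. This proves (i).

Since $r_*=e^{-\ell_*}$, part (iii) follows from (H2), \eqref{Aest} and \eqref{Blow}.

Finally $\partial_zv=i\omega/2$ and $\partial_{\bar z}v=Q-\partial_\zeta Q$. By Lemmas \ref{basic} and \ref{static} (i), the operator norm of $\nabla v$ is $|S|+O(1)$ almost everywhere in $B_{r_0}$. We have $|S|\le C/t$ for $t\ell\le T$. So \eqref{Zest} gives $\sup_\ell|S|=(1+O(\delta))\ell_*/2\pi$, which is (iv).
\end{proof}

\begin{proof}[Proof of Theorem B]
By \cite{Da}, a patch boundary which is smooth outside a finite set stays smooth outside the image of that set under the flow. So it suffices to find the order and the sign of $\xi$ at each corner.

The function $h$ is odd under reflection in the diagonal, so the square $(0,b)^2$ contributes nothing to $\xi_1$. At the origin we thus have
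\[
\xi_1=\int_b^a\!\!\int_0^bh\,dx_2\,dx_1=-\frac1{2\pi}\Big(\arctan\frac ab-\frac\pi4\Big).
\]
The corner $(a,b)$ has the same value. At the other two corners the roles of $a$ and $b$ are exchanged, and the sign is reversed. This proves (i).

For (ii) we may scale to $a=b=1$. Then $\xi_1=0$ and $\varpi=3/8$. The second component of $u_0$ on the bottom side is
\[
f(s)=\frac1{4\pi}\int_0^1\log\frac{s^2+y^2}{(1-s)^2+y^2}\,dy .
\]
Put $g(s)=\frac38s-f(s)+f(0)$. Then $g(0)=0$, and by strict concavity of $\arctan$,
\[
g'(s)=\frac1{2\pi}\Big(\arctan s+\arctan(1-s)-\frac\pi4\Big)>0\qquad\text{for }0<s<1 .
\]
By the symmetries of the square, $(u_0-u_0(0)-\frac38x^\perp)\cdot n$ equals $g(s)$ at $(s,0)$ and $(1,s)$. It equals $-g(s)$ at $(0,s)$ and $(s,1)$. Hence
\[
\xi_2=-\frac1\pi\int_0^1g(s)\Big(\frac1{s^2}+\frac{1-s^2}{(1+s^2)^2}\Big)ds<0 .
\]
By Theorem A and rotational symmetry, all four corners become flat.
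\end{proof}

\end{document}
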